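# Sublinear Seeds for Read-$k$ Branching Programs in Any Order

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a pseudorandom generator with seed length $\tilde O(n^{1-1/(2k+4)})$ for polynomial-size branching programs that read each of their $n$ input bits up to $k$ times. The generator does not know the order of the reads, and the order may depend on the input. To our knowledge, no seed length $o(n)$ was known for unknown orders, even for $k=2$. For constant $k$ and oblivious programs of width $n^{o(1)}$, we reduce the seed length to $n^{o(1)}$. The same bound follows for read-$k$ de Morgan formulas.

The proofs resemble the weak simulation method that Larsen, Weinstein and Yu introduced for dynamic data structures. We turn a distinguishing program into a one-way protocol that involves only a few segments of the program and has a tiny advantage over guessing. The main step uses a low-degree polynomial to convert a rare peak into an average correlation.

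## 1 Introduction

A generator *$\epsilon$-fools* a class of tests if every test accepts its output and a uniform $n$-bit string with probabilities that differ by at most $\epsilon$. Generators for branching programs are a basic tool for derandomizing small-space computation. For polynomial-size programs that read each bit once in a known order, Nisan [Nis92] achieved seed length $O(\log^2 n)$. Removing the assumption on the order took a line of work [BPW11, IMZ19, RSV13, HLV18] that led to the $O(\log^3 n)$ generator of Forbes and Kelley [FK18]. That generator also handles orders that depend on the input [CLTW23].

Much less is known when a bit may be read twice. Exponential lower bounds for read-$k$ programs are more than thirty years old [BRS93], but the best generators we know of are the following.

- Bogdanov, Papakonstantinou and Wan [BPW12] fool oblivious programs in an unknown order with seed length $(1-\Omega_k(1))n$.
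- Gurjar and Volk [GV20] obtain seed length $\tilde O(n^{1-1/2^{k-1}})$ for oblivious programs whose reading sequence is given to the generator.
- Impagliazzo, Meka and Zuckerman [IMZ19] fool all programs of size $Z$ with seed length $Z^{1/2+o(1)}$, which is trivial once $Z\ge n^2$.

This leaves a basic question: *can polynomial-size read-twice programs, in an unknown order, be fooled with a seed of length $o(n)$?* As far as we know, it was open even for the conjunction of two read-once programs with different orders.

We answer the question affirmatively, with polynomial stretch for every constant $k$. For narrow oblivious programs we obtain a subpolynomial seed. Section 1.2 states the results.

### 1.1 Techniques

**Read-once arguments.** Forbes and Kelley cut a program at the point where a Fourier character reaches a prescribed degree. The part before the cut is a low-degree polynomial, so bounded independence controls its second moment. The part after the cut reads different variables and can be bounded by $1$. A second read destroys this separation.

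Worst-case bounds on Fourier growth do not help at polynomial size. Majority has a read-once program of size $O(n^2)$, and its level-one Fourier mass is $\Theta(\sqrt n)$.

**The simulation of Larsen, Weinstein and Yu [LWY20].** These authors simulate a data structure by a one-way protocol that has only a tiny advantage. Following [PTW10], they sample memory cells and call a query *resolved* if all the relevant cells it reads are sampled. This event is rare, and the receiver cannot detect it.

Their Peak-to-Average Lemma removes the need to detect it. They take a low-degree polynomial that is large on the rare event, expand it into monomials, and keep the best monomial. That monomial involves few coordinates and gives an advantage on average. (Ko [Ko26] has since obtained stronger data structure bounds by a different simulation, which we do not use.)

#### 1.1.1 Our Techniques

Our argument resembles theirs, with segments of a program in place of cells and variables in place of queries.

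Let $\sigma\in\{\pm1\}^n$ be $t$-wise independent, and feed the program independent bits with means $\rho\sigma_i$. If this barely changes the acceptance probability, then the polarizing random walk of [CHHL19] gives a generator with seed length about $t/\rho^2$. We therefore need $t\ll\rho^2n$. In this regime the input as a whole may determine $\sigma$, and we must show that the program cannot use this information.

**Theorem 1 (One-Way Weak Simulation, informal).** *Let $1/\rho$ be somewhat larger than $b(r+1)^{k+1}$. Suppose a read-$k$ program of size $2^b$ distinguishes bits with means $\rho\sigma_i$ from unbiased bits. Then a receiver who sees only $M=\tilde O(k^2n/r)$ biased bits can guess a parity of $O(d)$ other signs with advantage $n^{-O(d)}$, where $d=\tilde O(kbr+\rho^2M)$.*

Such a receiver is ruled out by $\tilde O(d)$-wise independence, and this yields the generator.

To prove the theorem, cut the program into $r$ segments. By Taylor's formula, the distinguishing advantage is a sum of derivatives of order $q=O(\log(n/\epsilon))$. Each derivative involves $q$ variables, which are read by at most $qk$ segments. We sample those segments and call a variable *resolved* if no other segment reads it.

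The unsampled segments may know everything about $\sigma$. Once the states at the cuts are fixed, however, they contribute only a nonnegative weight that ignores the resolved variables. It then suffices to show that the derivative of the sampled part is small *relative to its own acceptance probability*. These acceptance probabilities can be summed over all choices of states at no cost.

The relative bound may fail with probability $2^{-O(br)}$ at most, because there are $2^{O(br)}$ choices of states. Its failure is our peak. It is exponentially rare, and it depends on too many signs for bounded independence to control it directly. The next lemma converts it into a prediction of few signs.

**Lemma 1 (Peak-to-Average Lemma for polynomials).** *Let $s\ge2$ be even and $l\ge1$. Let $(z,\sigma)$ be jointly distributed, with $\sigma\in\{\pm1\}^C$ and $|C|\le n$. For each $z$, let $P_z$ be a multilinear polynomial of degree at most $l$ whose squared coefficients sum to at most $1$. If*
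$$\Pr\big[\,|P_z(\sigma)|>(4s)^{l/2}\,\big]\ge 2^{1-s},$$
*then some nonempty $Y\subseteq C$ with $|Y|\le s+2l$ satisfies*
$$\mathbb E_z\Big|\,\mathbb E\Big[\prod_{i\in Y}\sigma_i\;\Big|\;z\Big]\Big|\ \ge\ n^{-(s+2l)}.$$

The proof has the same shape as that of [LWY20, Lemma 1]. Our polynomial is an even power, analyzed by the standard moment method. The Chebyshev polynomials of [LWY20] enter only in Corollary 2.

For narrow programs, a square suffices in place of a high power. The receiver is then itself a shorter read-$k$ program, so the simulation can be iterated.

Several ingredients are borrowed. The decomposition into segments is from [BRS93]. Taylor remainders were used to analyze polarizing walks in [CGLLS21]. Second moments under bounded independence drive [HLV18, FK18]. Level inequalities are summed over the rectangles of a protocol in [GRT21], among other places.

### 1.2 Applications: New Generators

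Throughout, $\tilde O$ hides a fixed power of $\log(n/\epsilon)$. All generators run in time polynomial in $n$.

**General read-$k$ programs.**

**Theorem 2.** *There is an explicit generator that $\epsilon$-fools all read-$k$ branching programs of size at most $2^b$, with seed length*
$$\tilde O\!\left(n\cdot (b^3/n)^{1/(2k+4)}\right).$$

For polynomial-size read-twice programs this is $\tilde O(n^{7/8})$. For polynomial size and error $1/\mathrm{poly}(n)$, it remains $o(n)$ up to $k=\Omega(\log n/\log\log n)$. For $k\ge5$ it also improves the exponent that [GV20] obtain for a known order.

**Narrow oblivious programs.** For constant width, the best bound we know of is the $n^{1/2+o(1)}$ of [IMZ19].

**Theorem 3.** *For every integer $h\ge1$, there is an explicit generator that $\epsilon$-fools all oblivious read-$k$ programs of width $w$, in any order, with seed length*
$$n^{2k/h}\cdot w^{k2^{h+2}}\cdot(\log(n/\epsilon))^{O(hk)}.$$
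*In particular, the seed length is $n^{o(1)}$ when $k$ is constant, $w=n^{o(1)}$ and $\epsilon\ge1/\mathrm{poly}(n)$.*

**Read-$k$ formulas.** Read-once formulas are fooled with a polylogarithmic seed [FK18]. For constant $k\ge2$, we know of nothing better than the bound $n^{1/3+o(1)}$ that [IMZ19] give for all linear-size de Morgan formulas.

**Corollary 1.** *De Morgan formulas in which each variable occurs at most $k$ times can be fooled explicitly with error $1/\mathrm{poly}(n)$ and seed length $n^{O(k/\log\log n)}$.*

**Intersections of read-once programs.** A conjunction of $K$ read-once programs is read-$K$. The original Peak-to-Average Lemma replaces $K$ by $\sqrt K$.

**Corollary 2.** *For constant $\epsilon$, conjunctions of $K$ polynomial-size read-once programs, each with its own order, can be $\epsilon$-fooled explicitly with seed length $\tilde O(n^{1-\Omega(1/\sqrt K)})$.*

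**Limitations.** We use the standard syntactic definition of read-$k$, which restricts every path in the graph. Our proofs do not cover programs restricted only on paths that some input follows. We also do not obtain a subpolynomial seed for polynomial width.

## 2 Organization

Section 3 defines the models and collects the tools we cite. Section 4 proves the simulation theorem and Lemma 1. Sections 5 and 6 prove Theorems 2 and 3, and Section 7 derives the corollaries. Appendix A proves the decomposition lemma.

## 3 Preliminaries

Logarithms are base two, $n$ is sufficiently large, and $0<\epsilon\le1/2$.

**Branching programs.** A branching program is a directed acyclic graph with one source, an accepting sink and a rejecting sink. Every non-sink node queries a variable and has one outgoing edge for each value in $\{\pm1\}$. The *size* is the number of nodes. The program is *read-$k$* if no source-to-sink path queries a variable more than $k$ times.

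An *oblivious* program of width $w$ and length $\ell$ has a fixed sequence of $\ell$ variables, a start state in $[w]$, and a set of accepting states. Each step applies a partial map that takes the current state and the value of the next variable to a new state. The program rejects if the map is undefined. It is read-$k$ if no variable occurs more than $k$ times in the sequence.

Both classes are closed under fixing variables.

**Fourier notation.** We identify $f:\{\pm1\}^n\to\mathbb R$ with its multilinear extension $f(y)=\sum_T\hat f(T)y^T$, where $y^T=\prod_{i\in T}y_i$. For $y\in[-1,1]^n$, the notation $x\sim y$ means that the bits $x_i$ are independent with means $y_i$. Thus $f(y)=\mathbb E_{x\sim y}f(x)$.

We write $f^{=l}$ and $f^{<q}$ for the parts of degree $l$ and of degree less than $q$, and $\partial_A$ for the mixed partial derivative in the variables of $A$. Norms are taken under the uniform distribution.

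**Fact 1 (Taylor's formula).** *Let $F$ be multilinear, and let $\theta\in[0,1]$ have density $q(1-\theta)^{q-1}$. Then*
$$F(y)-F^{<q}(y)=\mathbb E_\theta\sum_{|A|=q}y^A\,(\partial_AF)(\theta y).$$

On a monomial of degree $l\ge q$, this is the identity $\binom lq\mathbb E\,\theta^{l-q}=1$.

**Fact 2 (Hypercontractivity [O'D14, Chapter 9]).** *If $P$ has degree at most $l$ and $p\ge2$, then $\|P\|_p\le(p-1)^{l/2}\|P\|_2$.*

Let $\alpha$ take values in $[0,1]$, let $s\ge2$, and put $\mu=\mathbb E\alpha+2^{-s}$. Hölder's inequality gives $\|\alpha^{=l}\|_2^2\le\|\alpha\|_{s/(s-1)}\|\alpha^{=l}\|_s$. With Fact 2, this yields the usual level inequality
$$\|\alpha^{=l}\|_2\le s^{l/2}\mu^{1-1/s}\le 2s^{l/2}\mu. \tag{1}$$

**Fact 3 (Polarizing walks [CHHL19]).** *Let $\mathcal F$ be a class of Boolean functions closed under fixing variables. Let $X\in[-1,1]^n$ be a symmetric random vector with $\mathbb EX_i^2\ge\rho^2$ for all $i$ and $|\mathbb Ef(X)-f(0)|\le\eta$ for all $f\in\mathcal F$. Then an explicit function of $N=O(\rho^{-2}\log(n/\eta))$ independent copies of $X$ fools $\mathcal F$ with error $O(N\eta)$.*

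A vector $\sigma\in\{\pm1\}^n$ is *$t$-wise independent* if any $t$ or fewer of its coordinates are jointly uniform. Such a vector can be sampled from $O(t\log n)$ bits, and multiplying it by a random sign makes it symmetric.

**Lemma 2.** *Let $\mathcal F$ be closed under fixing variables. Suppose that $|\mathbb Ef(\rho\sigma)-f(0)|\le(\epsilon/n)^4$ for every $f\in\mathcal F$ and every $t$-wise independent $\sigma$. Then $\mathcal F$ can be $\epsilon$-fooled explicitly with seed length $O(t\rho^{-2}\log n\log(n/\epsilon))$.*

*Proof.* If $\rho<1/n$, use $n$ uniform bits. Otherwise apply Fact 3 to $X=\rho\sigma$. The error is $O(n^2\log(n/\epsilon))\cdot(\epsilon/n)^4\le\epsilon$. ∎

### 3.1 One-way prediction games

**Definition 1.** Let $\sigma\in\{\pm1\}^n$ be random, let $B,Y\subseteq[n]$ be disjoint, and let $\rho'\in[0,1]$. Alice holds $\sigma$ and sends Bob a sample $z\sim\rho'\sigma_B$. Bob then guesses $\sigma^Y$. His *advantage* is his best correlation with it, namely $\mathbb E_z|\mathbb E[\sigma^Y\mid z]|$.

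Let $\mathrm{adv}_\sigma(\rho,M,D)$ be the supremum of the advantage over all games with $\rho'\le\rho$, $|B|\le M$ and $1\le|Y|\le D$.

## 4 One-Way Weak Simulation of Read-$k$ Programs

Fix positive integers $k,b,q$ and $r\le n$. Let $s$ be the least even integer with
$$2^s\ge 8\cdot5^q\,n^{q+1}(r+1)^{qk}\,2^{(b+2)r}, \tag{2}$$
so that $q\le s=O(br+qk\log n)$. Put
$$m=\lfloor kn/r\rfloor+1,\qquad M=qkm,\qquad \rho=\frac1{20s(r+1)^k},\qquad d=s+\lceil48\rho^2M\rceil .$$

**Theorem 1 (restated).** *Let $\sigma\in\{\pm1\}^n$ have any distribution, and let $f$ be computed by a read-$k$ program of size at most $2^b$. If $|\mathbb Ef(\rho\sigma)-f(0)|>6\cdot5^{-q}$, then $\mathrm{adv}_\sigma(\rho,M,3d)\ge n^{-3d}$.*

We use the following form of the decomposition of [BRS93]. Appendix A contains a proof.

**Lemma 3.** *Such an $f$ is a sum of at most $2^{(b+2)r}$ functions of the form $g=a_1\cdots a_r$. In each summand, $a_j$ takes values in $\{0,1\}$ and depends on a set $X_j$ of at most $m$ variables, and each variable lies in at most $k$ of the sets $X_j$.*

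### 4.1 Sampling segments

Let $X_1,\dots,X_r\subseteq[n]$ be sets, called *segments*, such that each variable lies in at most $k$ of them. For $J\subseteq[r]$, define the resolved variables and the shared variables by
$$C_J=\bigcup_{j\in J}X_j\setminus\bigcup_{j\notin J}X_j,\qquad B_J=\bigcup_{j\in J}X_j\setminus C_J .$$

Let $\mathcal A_J$ consist of the $q$-element sets $A\subseteq\bigcup_jX_j$ that meet exactly the segments in $J$. Every such $A$ is contained in $C_J$. The family $\mathcal A_J$ is empty unless $|J|\le qk$, so at most $(r+1)^{qk}$ of these families are nonempty.

For a fixed $\theta\in[0,1]$ and a multilinear $G$, define
$$\Delta_JG(y)=\sum_{A\in\mathcal A_J}y^A(\partial_AG)(\theta y)=\sum_Tc_T\,\hat G(T)\,y^T . \tag{3}$$
Here $c_T=\theta^{|T|-q}\,|\{A\in\mathcal A_J:A\subseteq T\}|$ for $|T|\ge q$, and $c_T=0$ otherwise. In particular $0\le c_T\le2^{|T|}$. If $G$ involves only variables in $\bigcup_jX_j$, then Fact 1 reads
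$$G(y)-G^{<q}(y)=\mathbb E_\theta\sum_J\Delta_JG(y). \tag{4}$$

### 4.2 Proof of the simulation theorem

Assume that $\mathrm{adv}_\sigma(\rho,M,3d)<n^{-3d}$. We show that $|\mathbb Ef(y)-f(0)|\le6\cdot5^{-q}$ for $y=\rho\sigma$. Write $\delta=2^{-s}$ and
$$\lambda=4s\rho=\frac1{5(r+1)^k}\le\frac15 .$$

**Low degrees.** Games with $B=\emptyset$ give $|\mathbb E\sigma^T|<n^{-3d}$ for $1\le|T|<q$. Hence
$$|\mathbb Ef^{<q}(y)-f(0)|\le n^{q-3d}\le\delta. \tag{5}$$

**One sample of segments.** Fix a summand $g$ from Lemma 3, a value of $\theta$, and a set $J$ with $\mathcal A_J\neq\emptyset$. Write $B=B_J$ and $C=C_J$. Both sets have size at most $M$.

Factor $g=\alpha\beta$, where $\alpha=\prod_{j\in J}a_j$ and $\beta=\prod_{j\notin J}a_j$. Let $\alpha_z$ be the function of $x_C$ obtained from $\alpha$ by fixing $x_B=z$. Since $\beta$ does not depend on $x_C$,
$$g(\theta y)=\mathbb E_{x\sim\theta y}\big[\beta(x)\,\alpha_{x_B}(\theta y_C)\big],\qquad \Delta_Jg(y)=\mathbb E_{x\sim\theta y}\big[\beta(x)\,\Delta_J\alpha_{x_B}(y_C)\big]. \tag{6}$$

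From now on $z=x_B$. This is Alice's message in a game with $\rho'=\theta\rho$. Put $\mu_z=\hat\alpha_z(\emptyset)+\delta$, and for $l\ge1$ define
$$P_l=\sum_{|T|=l}c_T\,\hat\alpha_z(T)\,\sigma^T,\qquad P'_l=\sum_{|T|=l}\theta^l\,\hat\alpha_z(T)\,\sigma^T ,$$
where $T$ ranges over subsets of $C$. Then
$$\Delta_J\alpha_z(y_C)=\sum_{l\ge q}\rho^lP_l,\qquad \alpha_z(\theta y_C)=\mu_z-\delta+\sum_{l\ge1}\rho^lP'_l .$$

**Levels above $d$.** By Cauchy–Schwarz, both $|P_l|$ and $|P'_l|$ are at most $2^l\binom Ml^{1/2}$. For $l>d\ge48\rho^2M$,
$$(2\rho)^l\binom Ml^{1/2}\le\left(\frac{12\rho^2M}{l}\right)^{l/2}\le2^{-l}.$$
So these levels contribute at most $2^{-d}\le\delta$ to each of the two sums, for every $(z,\sigma)$.

**Levels up to $d$.** For fixed $z$, inequality (1) bounds the $2$-norms of $P_l$ and $P'_l$, as polynomials in $\sigma_C$, by $2^{l+1}s^{l/2}\mu_z$. Divide by this quantity and apply Lemma 1. Its conclusion would give a game with $Y\subseteq C$, $|Y|\le3d$ and advantage at least $n^{-3d}$, contrary to our assumption. So each of the inequalities
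$$|P_l|\le2(4s)^l\mu_z,\qquad |P'_l|\le2(4s)^l\mu_z\qquad(1\le l\le d)$$
fails with probability less than $2\delta$. Levels above $n$ vanish, so all the inequalities hold together except with probability at most $4n\delta$.

**The relative bound.** Suppose they all hold. Since $\sum_{l\ge1}\lambda^l\le1/4$, we have
$$\alpha_z(\theta y_C)\ge\mu_z-\delta-\mu_z/2-\delta ,$$
and so $\mu_z\le2\alpha_z(\theta y_C)+4\delta$. Therefore
$$|\Delta_J\alpha_z(y_C)|\le\tfrac52\lambda^q\mu_z+\delta\le5\lambda^q\,\alpha_z(\theta y_C)+3\delta .$$

On the exceptional event we use the bound $|\Delta_J\alpha_z(y_C)|\le|\mathcal A_J|\le n^q$. It holds because every $\partial_A\alpha_z$ is bounded by $1$ on $[-1,1]^C$. Substituting into (6) and using $0\le\beta\le1$ gives
$$\mathbb E_\sigma|\Delta_Jg(y)|\le5\lambda^q\,\mathbb E_\sigma\, g(\theta y)+7n^{q+1}\delta. \tag{7}$$

**Summation.** Sum (7) over $J$ and over the summands $g$, and average over $\theta$. The values $g(\theta y)$ add up to $f(\theta y)\le1$. By (4), (5) and (2),
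$$|\mathbb Ef(y)-f(0)|\le\delta+5\big(\lambda(r+1)^k\big)^q+7n^{q+1}(r+1)^{qk}2^{(b+2)r}\delta\le5^{1-q}+5^{-q}.$$
This equals $6\cdot 5^{-q}$, as required. ∎

### 4.3 Proof of the Peak-to-Average Lemma

Let $p$ be the least even integer with $pl\ge s$. Then $2\le p\le s$ and $pl\le s+2l$. Define
$$Q_z=\big(P_z/(4s)^{l/2}\big)^p ,$$
reduced to a multilinear polynomial on $\{\pm1\}^C$. It has degree at most $s+2l$. It is nonnegative on the cube and exceeds $1$ on the peak, so
$$\mathbb E\,Q_z(\sigma)\ge2^{1-s}.$$

By Fact 2, its constant coefficient satisfies
$$\hat Q_z(\emptyset)=\frac{\|P_z\|_p^p}{(4s)^{lp/2}}\le\Big(\frac p{4s}\Big)^{lp/2}\le2^{-s}.$$
Since $Q_z\ge0$, every coefficient satisfies $|\hat Q_z(Y)|\le\hat Q_z(\emptyset)\le2^{-s}$. Expanding into monomials gives
$$2^{-s}\le\sum_{1\le|Y|\le s+2l}\mathbb E\big[\hat Q_z(Y)\,\sigma^Y\big]\le2^{-s}\sum_{1\le|Y|\le s+2l}\mathbb E_z\big|\mathbb E[\sigma^Y\mid z]\big| .$$
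The last sum has at most $n^{s+2l}$ terms, so one of them is at least $n^{-(s+2l)}$. ∎

## 5 The Generator for General Read-$k$ Programs

It remains to bound Bob's advantage.

**Lemma 4.** *Let $u\ge12\rho^2M$ be a positive integer, and let $\sigma$ be $(D+u)$-wise independent. Then $\mathrm{adv}_\sigma(\rho,M,D)\le2^{-u}$.*

We first use the lemma to prove Theorem 2.

*Proof of Theorem 2.* Put $L=(n/b^3)^{1/(2k+4)}$. We must achieve seed length $\tilde O(n/L)$. If $L<2$, use $n$ uniform bits. Otherwise $k\le\log n$, and we choose
$$r=\lfloor L\rfloor-1\ge L/3,\qquad q=\lceil2\log(n/\epsilon)\rceil+2 .$$
Define $s,M,\rho,d$ as in Section 4. Let $u=3d\lceil\log n\rceil+1$ and $t=3d+u$.

By Lemma 4, every $t$-wise independent $\sigma$ has $\mathrm{adv}_\sigma(\rho,M,3d)<n^{-3d}$. Theorem 1 then gives
$$|\mathbb Ef(\rho\sigma)-f(0)|\le6\cdot5^{-q}\le(\epsilon/n)^4 .$$
Lemma 2 yields a generator with seed length $\tilde O(d\rho^{-2})=\tilde O(s\rho^{-2}+M)$.

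Here $M=\tilde O(n/r)=\tilde O(n/L)$. Also $s=\tilde O(br)$, so
$$s\rho^{-2}=400s^3(r+1)^{2k}=\tilde O(b^3L^{2k+3})=\tilde O(n/L).\qquad∎$$

### 5.1 Low advantage under bounded independence

*Proof of Lemma 4.* Let $\phi:\{\pm1\}^B\to\{\pm1\}$ be Bob's strategy. Since $B$ and $Y$ are disjoint,
$$\mathbb E[\phi(z)\sigma^Y]=\sum_{T\subseteq B}\hat\phi(T)\,\rho'^{\,|T|}\,\mathbb E\,\sigma^{T\cup Y}.$$
The terms with $|T|\le u$ vanish, because $1\le|T\cup Y|\le D+u$. By Cauchy–Schwarz, the remaining terms total at most
$$\Big(\sum_{l>u}\binom Ml\rho^{2l}\Big)^{1/2}\le\Big(\sum_{l>u}(3\rho^2M/l)^l\Big)^{1/2}\le\Big(\sum_{l>u}4^{-l}\Big)^{1/2}\le2^{-u}.\qquad∎$$

## 6 The Generator for Narrow Oblivious Programs

The simulation in this section runs two copies of the sampled segments side by side. The two copies receive separate samples of each resolved variable. To iterate, we allow inputs over larger alphabets.

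### 6.1 Channels

A *channel of strength at most $\gamma<1$* consists of a distribution $\nu$ on a finite set $\Omega$ and a function $\phi:\Omega\to[-\gamma,\gamma]$ with $\mathbb E_\nu\phi=0$. On input $y\in[-1,1]$, it outputs $\omega$ with probability $\nu(\omega)(1+y\phi(\omega))$.

A *system* is an oblivious program $f$ whose inputs $x_1,\dots,x_n$ are drawn independently, with $x_v$ the output of a channel $(\nu_v,\phi_v)$ on $y_v$. Its acceptance probability $F(y)$ is multilinear in $y$, with coefficients
$$\hat F(T)=\mathbb E_{\nu}\Big[f(x)\prod_{v\in T}\phi_v(x_v)\Big].$$
For example, uniform $\nu_v$ on $\{\pm1\}$ and $\phi_v(x)=\rho x$ give $F(y)=f(\rho y)$.

We need two properties. First, suppose all channels have strength at most $\gamma>0$. The products $\prod_{v\in T}\phi_v$ are orthogonal and have norms at most $\gamma^{|T|}$. Bessel's inequality gives
$$\sum_T\gamma^{-2|T|}\hat F(T)^2\le1. \tag{8}$$

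Second, on an input $\sigma\in\{\pm1\}$, two independent outputs of a channel of strength at most $\gamma<1/2$ form one output of a channel of strength at most $2\gamma$. To see this, write $\phi,\phi'$ for the values of $\phi$ at the two outputs. Then
$$(1+\sigma\phi)(1+\sigma\phi')=(1+\phi\phi')\Big(1+\sigma\,\frac{\phi+\phi'}{1+\phi\phi'}\Big).$$
The first factor is a probability density with respect to $\nu\times\nu$. Under that density the fraction has mean zero, and its absolute value is at most $2\gamma/(1+\gamma^2)$.

### 6.2 Iterating the simulation

Fix $h$ and set
$$q_0=\lceil4\log(n/\epsilon)\rceil+1,\qquad q_{i+1}=5\lceil\log n\rceil\,q_i,\qquad t=2q_h,$$
$$R=\lceil n^{1/h}\rceil,\qquad r=2kq_hR,\qquad \gamma=\frac1{4(r+1)^k\,w^{k2^{h+1}}}.$$
We may assume $k\le\log n$ and $\gamma\ge1/n$, since otherwise the bound in Theorem 3 exceeds $n$.

For $0\le i\le h$, call a system *level-$i$* if its program is read-$k$, has width at most $w^{2^i}$ and has length at most $\max(r,kn/R^i)$, and its channels have strength at most $2^{i-h}\gamma$.

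**Lemma 5.** *For every level-$i$ system and every $t$-wise independent $\sigma$,*
$$\mathbb E\,|F(\sigma)-F^{<q_i}(\sigma)|\le2^{1-q_i}.$$

*Proof of Theorem 3.* Apply Lemma 5 at level $0$ to $F(y)=f(\rho y)$, with $\rho=2^{-h}\gamma$. Since $\mathbb EF^{<q_0}(\sigma)=f(0)$, we get $|\mathbb Ef(\rho\sigma)-f(0)|\le(\epsilon/n)^4$. Lemma 2 gives seed length
$$O\big(q_h4^h\gamma^{-2}\log n\log(n/\epsilon)\big).$$
This is the claimed bound, because $q_h=(\log(n/\epsilon))^{O(h)}$. For the final assertion of the theorem, let $h$ tend to infinity slowly. ∎

*Proof of Lemma 5.* We use downward induction on $i$. Write $q=q_i$ and $W=w^{2^i}$, and let $\ell$ be the length of the program.

**Short programs.** Suppose $\ell\le r$, which always holds when $i=h$. Then $F$ involves at most $r$ variables, and $|\hat F(T)|\le\gamma^{|T|}$. Hence
$$|F(\sigma)-F^{<q}(\sigma)|\le\sum_{l\ge q}(r\gamma)^l\le2^{1-q}.$$

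**Sampling.** Now suppose $\ell>r$, so that $i<h$ and $\ell\le kn/R^i$. Cut the reading sequence into $r$ nonempty intervals of length at most $2\ell/r$. Let $X_j$ be the set of variables read in interval $j$, and use the notation of Section 4.1. Fix $\theta$ and a set $J$ with $\mathcal A_J\ne\emptyset$, and write $B=B_J$ and $C=C_J$.

Let $\tau$ specify a start state and an end state for each interval in $J$. There are at most $W^{2qk}$ choices of $\tau$. Let $\alpha_\tau$ indicate that each interval in $J$ takes its start state to its end state. Let $\beta_\tau$ indicate that the remaining intervals join these pieces into an accepting computation. Then $f=\sum_\tau\alpha_\tau\beta_\tau$, and $\beta_\tau$ does not depend on $x_C$.

Concatenating the intervals in $J$ shows that $\alpha_\tau$ has an oblivious read-$k$ program of width $W$ and length at most
$$qk\cdot2\ell/r\le kn/R^{i+1}.$$

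Let $z$ be the output of the channels in $B$ on input $\theta\sigma_B$. Let $G_z$ be the acceptance polynomial of $\alpha_\tau$ with $x_B=z$ fixed, and put $P_\tau=\Delta_JG_z(\sigma_C)$. As in (6),
$$\mathbb E_\sigma|\Delta_JF(\sigma)|\le\sum_\tau\mathbb E_{\sigma,z}|P_\tau|. \tag{9}$$

**The second moment for uniform signs.** If $\sigma$ is uniform, then $z$ is independent of $\sigma_C$. By (3) and (8),
$$\mathbb EP_\tau^2\le\max_{l\ge q}(2\gamma)^{2l}=(2\gamma)^{2q}.$$

**The second moment for $t$-wise independent signs.** Expand the square:
$$\mathbb E_zP_\tau^2=\sum_{A,A'\in\mathcal A_J}\sigma^A\sigma^{A'}H_{A,A'}(\sigma),\qquad H_{A,A'}(\sigma)=\mathbb E_z\big[(\partial_AG_z)(\theta\sigma_C)\,(\partial_{A'}G_z)(\theta\sigma_C)\big].$$

The derivative $(\partial_AG_z)(\theta\sigma_C)$ is the expectation of $\alpha_\tau(z,x_C)\prod_{v\in A}\phi_v(x_v)$. In this expectation, $x_v\sim\nu_v$ for $v\in A$, and $x_v$ is the channel output on $\theta\sigma_v$ for $v\in C\setminus A$. Represent the second derivative in the same way, using an independent sample $x'_C$.

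Condition on $x_A$ and $x'_{A'}$, whose distribution does not depend on $\sigma$. Each coordinate now supplies at most two independent outputs of the channel $(\nu_v,\theta\phi_v)$ on $\sigma_v$. By Section 6.1, these form a single channel of strength at most $2^{i+1-h}\gamma$.

The product $\alpha_\tau(z,x_C)\,\alpha_\tau(z,x'_C)$ is computed by running the two copies in lockstep. This has width $W^2$ and the same reading sequence, so the program is still read-$k$. Thus, on $\{\pm1\}^n$, the function $H_{A,A'}$ is an average of functions $cF'$, where $|c|\le1$ and $F'$ belongs to a level-$(i+1)$ system.

For each such $F'$, the polynomial $\sigma^A\sigma^{A'}F'^{<q_{i+1}}(\sigma)$ has degree at most $2q+q_{i+1}\le t$. So it has the same mean under our distribution as under the uniform one. Apply the induction hypothesis to both distributions. It follows that the two means of $\sigma^A\sigma^{A'}H_{A,A'}(\sigma)$ differ by at most $2^{2-q_{i+1}}\le4n^{-5q}$.

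There are at most $n^{2q}$ pairs $(A,A')$, and $\gamma\ge1/n$. Therefore
$$\mathbb EP_\tau^2\le(2\gamma)^{2q}+4n^{-3q}\le2(2\gamma)^{2q}.$$

**Summation.** Hence $\mathbb E|P_\tau|\le2(2\gamma)^q$. By (4) and (9),
$$\mathbb E\,|F(\sigma)-F^{<q}(\sigma)|\le(r+1)^{qk}\,W^{2qk}\cdot2(2\gamma)^q\le2^{1-q}.\qquad∎$$

## 7 Reductions

### 7.1 Read-$k$ formulas

*Proof of Corollary 1.* Push all negations to the leaves. We recall why a formula with $N$ leaves has an oblivious program of width at most $\log N+2$ that reads each leaf once.

A literal needs width $2$. At a gate, evaluate the larger subformula first. If its value determines the gate, wait in one extra state while the smaller subformula is read. Otherwise evaluate the smaller subformula, which has at most $N/2$ leaves. The width bound follows by induction.

We may assume $k\le\log n$. Then $N\le kn$, and the program is read-$k$ with width $O(\log n)$. Apply Theorem 3 with $h=\lfloor\frac12\log\log n\rfloor$. The second and third factors in its bound are $2^{O(k\sqrt{\log n}\log\log n)}$, so the seed length is $n^{O(k/\log\log n)}$. ∎

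### 7.2 Intersections of read-once programs

We use [LWY20, Lemma 1] for a constant peak, where it is a form of approximate inclusion–exclusion [LN90].

**Fact 4.** *For every $\eta>0$ there is a constant $c$ with the following property. If $\psi:\{0,1\}^K\to\mathbb R$ satisfies $\sum_a|\psi(a)|\le1$ and $\max_a|\psi(a)|\ge\eta$, then some $Y\subseteq[K]$ with $|Y|\le c\sqrt K$ satisfies*
$$\sum_{a'\in\{0,1\}^Y}\Big|\sum_{a:\,a_Y=a'}\psi(a)\Big|\ge2^{-c\sqrt K}.$$

*Proof of Corollary 2.* Take $\eta=\epsilon/2$ and $k=\lceil c\sqrt K\rceil$. We may assume $k\le\log n$. Let $Z$ bound the sizes of the $K$ programs. Use Theorem 2 for read-$k$ programs of size $2^{k+1}Z$, with error $2^{-k-1}$. The seed length is $\tilde O(n^{1-\Omega(1/\sqrt K)})$.

Consider the joint distribution of the $K$ outputs, once under the generator and once under a uniform input. Let $\psi$ be half their difference. If the conjunction is not $\epsilon$-fooled, then $|\psi(1,\dots,1)|\ge\eta$.

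By Fact 4, the outputs of some set of at most $k$ programs have total variation distance at least $2^{-k}$ under the two distributions. So some Boolean function of these outputs distinguishes with advantage at least $2^{-k}$. That function is computed by running the programs in turn and remembering their answers. This is a read-$k$ program of size at most $2^{k+1}Z$, a contradiction. ∎

## A Proof of Lemma 3 [BRS93]

For nodes $u$ and $v$, let $X(u,v)$ be the set of variables queried on some path from $u$ to $v$, not counting the query at $v$. If $v'$ lies on a path from $u$ to $v$, then $X(u,v')\subseteq X(u,v)$.

Follow the path of an accepted input, and let $u_0$ be the source. Given $u_{j-1}$, let $e_j=(v_j,u_j)$ be the first edge of the remaining path with $|X(u_{j-1},u_j)|\ge m$. Stop when there is no such edge. Call the resulting list $e_1,\dots,e_c$ the *trace* of the input, and let $u_{c+1}$ be the accepting sink.

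Each variable lies in at most $k$ of the sets $X(u_{j-1},u_j)$, for $1\le j\le c+1$. Otherwise, concatenating suitable paths would give a source-to-sink path that queries it $k+1$ times. Thus $cm\le kn$, and so $c<r$. The program has at most $2^{b+1}$ edges, so there are at most $2^{(b+2)r}$ traces.

Fix a trace that occurs. For $j\le c$, let $a_j(x)$ indicate that the computation on $x$ started at $u_{j-1}$ traverses $e_j$. Let $X_j$ consist of $X(u_{j-1},v_j)$ and the variable queried at $v_j$. Let $a_{c+1}(x)$ indicate that the computation started at $u_c$ accepts, and put $X_{c+1}=X(u_c,u_{c+1})$.

Each $a_j$ depends only on $X_j$. By the choice of the cuts, $|X_j|\le m$. Also $X_j\subseteq X(u_{j-1},u_j)$, so each variable lies in at most $k$ of the sets $X_j$.

By the monotonicity of $X(u,\cdot)$, the product $a_1(x)\cdots a_{c+1}(x)$ equals $1$ exactly when $x$ is accepted with this trace. Pad the product with constant factors $1$ until it has $r$ factors. Summing over all traces gives $f$. ∎
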